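\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\tr}{\operatorname{tr}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{On the weak Leopoldt conjecture for certain $p$-adic Lie extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L/K$ be a finitely ramified $p$-adic Lie extension of a number field, with torsion-free Galois group. We prove the weak Leopoldt conjecture for $L$, and for its compositum with any finite abelian extension of $K$, in the following cases.
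\begin{enumerate}[(i)]
\item $K$ is $\Q$ or an imaginary quadratic field.
\item $K$ is a complex cubic field.
\item $K$ is a totally imaginary quartic field and $L$ is not CM.
\end{enumerate}
The prime $p$ and the Lie algebra are arbitrary, and $L$ need not contain a $\Z_p$-extension.
\end{abstract}

\maketitle

\section{Introduction}

Leopoldt's conjecture predicts that, for a number field $F$ and a prime $p$, the $p$-adic closure of the units of $F$ has the same rank as $\cO_F^\times$. The difference $\delta(F)$ of the two ranks is the Leopoldt defect. For abelian extensions of $\Q$ or of an imaginary quadratic field, the conjecture is a theorem of Ax and Brumer \cite{Ax65}, \cite{Br67}. For arbitrary $F$, Waldschmidt \cite{Wa81} showed that $\delta(F)$ is at most half the unit rank. Refinements that use the Galois action, and settle some non-abelian cases, were obtained in \cite{EKW84}, \cite{La89}, \cite{Ro92} and \cite{Ma23}.

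Iwasawa theory uses a version for infinite extensions (see \cite{Ng84}, \cite{OV02}). By a \emph{$p$-adic Lie extension} of a number field $K$ we mean a Galois extension $L/K$, ramified at finitely many places, whose group $G$ is a $p$-adic Lie group of dimension $d\ge1$. Let $S$ be a finite set of places of $K$ containing the ramified places and those above $p$ and $\infty$. Let $K_S$ be the maximal extension of $K$ unramified outside $S$. The \emph{weak Leopoldt conjecture} for $L$ asserts that, for every such $S$,
$$H^2(\Gal(K_S/L),\Q_p/\Z_p)=0.$$
When $L$ contains the cyclotomic $\Z_p$-extension, this goes back to Iwasawa \cite{Iw73}. When $G\cong\Z_p^d$, it follows from Leopoldt's conjecture for $K$, see \cite{Gr78}, \cite{Ng84}. It also holds for pro-$p$ extensions unramified outside $p$ of a $p$-rational field, since the relevant pro-$p$ Galois group is then free \cite{MN90}. The argument for $\Z_p^d$ bounds the rank of an Iwasawa module by the rank of its $G$-coinvariants. Balister and Howson \cite{BH97} showed that this bound fails for non-solvable $G$. Thus, when $G$ has semisimple Lie algebra, the argument does not apply even if Leopoldt's conjecture is trivially true for $K$.

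Here we treat arbitrary Lie algebras over base fields of unit rank at most one. Choose an open normal uniform subgroup $U\subseteq G$ and put
$$U_n=U^{p^n},\qquad K_n=L^{U_n},$$
so that $[K_n:K]=[G:U]p^{dn}$. We call a subfield of $\Qbar$ \emph{CM} if it is totally real or is a totally imaginary quadratic extension of a totally real field.

\begin{thm}\label{main}
Let $p$ be any prime and let $L/K$ be a $p$-adic Lie extension of dimension $d$ with torsion-free Galois group. Assume one of the following.
\begin{enumerate}[(i)]
\item $K$ is $\Q$ or an imaginary quadratic field.
\item $K$ is a complex cubic field.
\item $K$ is a totally imaginary quartic field and $L$ is not CM.
\end{enumerate}
Then for every finite abelian extension $K'/K$ the weak Leopoldt conjecture holds for $LK'$, and
$$\delta(K_nK')=O\left([K_nK':\Q]^{1-1/d}\right)\qquad(n\to\infty).$$
\end{thm}

For an example, let $p=3$ and let $K$ be $\Q(\sqrt{-3})$ or a non-CM quadratic extension of it. Take any elliptic curve $x^3+y^3+z^3=3txyz$ with $t\in K$ that has no complex multiplication. Its $3$-torsion is $K$-rational. So the image of its projective $3$-adic representation lies in the kernel of $\mathrm{PGL}_2(\Z_3)\to\mathrm{PGL}_2(\F_3)$, which is torsion-free, and Theorem \ref{main} applies to the field $L$ cut out by this representation. The Lie algebra is $\mathfrak{sl}_2$ by Serre's open image theorem, so $L$ contains no $\Z_p$-extension of any number field.

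Theorem \ref{main} is deduced from a statement valid over every number field. An Artin representation $V$ of $\Gal_K$ has a Leopoldt defect $\delta_K(V)$ (Definition \ref{defect}). We put $d_K^+(V)=\sum_{v\mid\infty}\dim V^{\Gal_{K_v}}$.

\begin{thm}\label{general}
Let $L/K$ be a $p$-adic Lie extension of dimension $d$ with torsion-free Galois group, and let $V\ne0$ be an Artin representation of $\Gal_K$.
\begin{enumerate}[(i)]
\item There is an \emph{integer} $e(V)\ge0$ such that
$$\delta_{K_n}(V)=e(V)[K_n:K]+O(p^{(d-1)n}).$$
\item One has $e(V)\le d_K^+(V)/2$. The inequality is strict unless $L$ and the field cut out by $V$ are both CM.
\end{enumerate}
\end{thm}

Part (i) rests on the growth theorem of Harris \cite{Ha79}. It is an arithmetic instance of the integrality of limiting Betti numbers in $p$-adic analytic towers, for which see \cite{FL06} and \cite{BLLS14}. Part (ii) rests on the transcendence theorems of Waldschmidt and Roy. At each finite layer these leave a fixed proportion of the unit rank unaccounted for. In the cases of Theorem \ref{main} that proportion is too small to be compatible with $e(V)\ge1$. We do not prove the conjecture over general base fields; Remark \ref{limit} explains where the method stops.

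Section 2 collects what we need on Leopoldt defects, $p$-adic logarithms, Iwasawa algebras and Galois cohomology. Section 3 reduces Theorem \ref{main} to an estimate at finite layers. Section 4 contains the proofs of both theorems.

\section{Preliminaries}

Fix embeddings $\Qbar\subseteq\Qbar_p$ and $\Qbar\subseteq\mathbb{C}$, and let $c\in\Gal_\Q$ be complex conjugation. A subfield of $\Qbar$ is CM exactly when it lies in a Galois extension of $\Q$ in whose group $c$ is central. In particular it is CM if and only if all number fields inside it are.

An Artin representation of $\Gal_K$ is a finite dimensional $\Qbar$-representation $V$ with open kernel. We write $V_p=V\otimes_{\Qbar}\Qbar_p$, and use the same letter for $V$ and its restrictions. For a number field $F$ with $K\subseteq F\subseteq K_S$ we put $\Gal_{F,S}=\Gal(K_S/F)$.

\subsection{Leopoldt defects of Artin representations}

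For a number field $F$, let $\cK_F$ be the kernel of the $\Qbar_p$-linear map
$$\lambda_F:\cO_F^\times\otimes_\Z\Qbar_p\longrightarrow F\otimes_\Q\Qbar_p=\prod_{\sigma:F\hookrightarrow\Qbar}\Qbar_p,\qquad \epsilon\otimes1\longmapsto(\log_p\sigma\epsilon)_\sigma.$$
Thus $\delta(F)=\dim\cK_F$. If $F'/F$ is finite Galois, then $\lambda_{F'}$ is $\Gal(F'/F)$-equivariant and $\cK_F$ is the space of invariants of $\cK_{F'}$.

\begin{defn}\label{defect}
Let $V$ be an Artin representation of $\Gal_K$ that factors through a finite Galois extension $F/K$. Its Leopoldt defect is
$$\delta_K(V)=\dim\Hom_{\Gal(F/K)}(V_p,\cK_F).$$
\end{defn}

This does not depend on $F$, and $\delta_K(\mathbf{1})=\delta(K)$. Both $\delta_K$ and $d_K^+$ are additive in $V$. By Frobenius reciprocity and Mackey's formula they are invariant under induction: for a subfield $k\subseteq K$,
\begin{equation}\label{ind}
\delta_k(\Ind_K^kV)=\delta_K(V),\qquad d_k^+(\Ind_K^kV)=d_K^+(V).
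\end{equation}
By Dirichlet's theorem, $(\cO_F^\times\otimes\Q)\oplus\Q$ is the permutation representation on the archimedean places of $F$. Hence
\begin{equation}\label{dirichlet}
\dim\Hom_{\Gal(F/K)}(V,\cO_F^\times\otimes\Qbar)=d_K^+(V)-\dim V^{\Gal_K}.
\end{equation}

The defect can be read off from the space $Z^1$ of continuous $1$-cocycles.

\begin{lem}\label{cocycles}
Let $S$ be a finite set of places of $K$ containing those above $p$ and $\infty$, and let $V$ be an Artin representation of $\Gal_{K,S}$. Then
$$\dim Z^1(\Gal_{K,S},V_p)=\delta_K(V)+([K:\Q]+1)\dim V-d_K^+(V).$$
\end{lem}
\begin{proof}
Choose a finite Galois extension $F/K$ inside $K_S$ through which $V$ factors, and put $\Delta=\Gal(F/K)$. By class field theory, the maximal abelian pro-$p$ quotient of $\Gal_{F,S}$, tensored over $\Z_p$ with $\Qbar_p$, is $\operatorname{coker}\lambda_F$. Inflation-restriction then gives
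$$H^1(\Gal_{K,S},V_p)=\Hom_\Delta(\operatorname{coker}\lambda_F,V_p).$$
The $\Delta$-module $F\otimes_\Q\Qbar_p$ is a sum of $[K:\Q]$ copies of the regular representation. By semisimplicity and (\ref{dirichlet}),
$$\dim H^1(\Gal_{K,S},V_p)=[K:\Q]\dim V-\left(d_K^+(V)-\dim V^{\Gal_K}\right)+\delta_K(V).$$
It remains to add the dimension $\dim V-\dim V^{\Gal_K}$ of the space of coboundaries.
\end{proof}

\subsection{Matrices of $p$-adic logarithms}

Let $\mathcal{L}\subseteq\Qbar_p$ be the $\Qbar$-span of the logarithms of the algebraic numbers that are $p$-adic units.

\begin{thm}\cite{Br67}\label{brumer}
If the $p$-adic logarithms of finitely many algebraic $p$-adic units are linearly independent over $\Q$, then they are linearly independent over $\Qbar$.
\end{thm}

The next statement is a special case of Roy's extension of \cite{Wa81} to algebraic coefficients.

\begin{thm}\cite[Corollary 1]{Ro92}\label{roy}
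Let $B$ be a $u\times t$ matrix with entries in $\mathcal{L}$, where $u,t\ge1$. Suppose that $xBy\ne0$ for every nonzero row vector $x\in\Qbar^u$ and every nonzero column vector $y\in\Qbar^t$. Then
$$\rank B\ge\frac{ut}{u+t}.$$
\end{thm}

These two theorems give the following known bound (see \cite{La89}, \cite{Ma23}). We include the deduction.

\begin{prop}\label{artin}
Let $\tau$ be an irreducible Artin representation of $\Gal_\Q$, with $t=\dim\tau$ and $u=d_\Q^+(\tau)$. Then
$$\delta_\Q(\tau)\le\frac{u^2}{u+t}.$$
\end{prop}
\begin{proof}
As $\delta(\Q)=0$, we may assume that $\tau$ is nontrivial. Let it factor through $\Delta=\Gal(F/\Q)$. By (\ref{dirichlet}), the space $H=\Hom_\Delta(\tau,\cO_F^\times\otimes\Qbar)$ has dimension $u$. If $u=0$ then $\delta_\Q(\tau)=0$, so assume $u\ge1$.

Let $\ell:\cO_F^\times\otimes\Qbar_p\to\Qbar_p$ be the linear extension of $\log_p$, and define a pairing
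$$B:(H\otimes_{\Qbar}\Qbar_p)\times\tau_p\to\Qbar_p,\qquad B(\varphi,y)=\ell(\varphi(y)).$$
For $\sigma\in\Delta$, the $\sigma$-coordinate of $\lambda_F(\varphi(y))$ is $\ell(\sigma\varphi(y))=B(\varphi,\sigma y)$. So $\varphi$ takes values in $\cK_F$ if and only if $B(\varphi,-)=0$. This shows that $\delta_\Q(\tau)=u-\rank B$.

In bases of $H$ and $\tau$, the matrix of $B$ has entries in $\mathcal{L}$. Let $\varphi\in H$ and $y\in\tau$ be nonzero. Since $\tau$ is irreducible, $\varphi(y)$ is a nonzero element of $\cO_F^\times\otimes\Qbar$. The only units killed by $\log_p$ are roots of unity, so $\ell$ is injective on $\cO_F^\times\otimes\Qbar$ by Theorem \ref{brumer}. Hence $B(\varphi,y)\neq0$, and Theorem \ref{roy} gives $\rank B\ge ut/(u+t)$.
\end{proof}

\subsection{Modules over Iwasawa algebras}

Let $U$ be a uniform pro-$p$ group of dimension $d\ge1$ and let $U_n=U^{p^n}$. The ring $\Z_p[[U]]$ is a Noetherian domain \cite[Chapter 7]{DDMS99}. The rank of a module over it is the dimension of its base change to the skew field of fractions.

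\begin{thm}\cite{Ha79}, \cite[Theorem 2.1]{BLLS14}\label{harris}
If $M$ is a finitely generated $\Z_p[[U]]$-module of rank $r$, then
$$\rank_{\Z_p}M_{U_n}=rp^{dn}+O(p^{(d-1)n}).$$
\end{thm}
\begin{proof}
Conventions on the filtration vary, so we recall the argument for ours. Put $R=\Z_p[[U]]$, and first let $M=R/Rf$ with $f\ne0$. Dividing $f$ by a power of $p$ does not change $M_{U_n}\otimes\Q_p$, so we may assume that its image $\bar f$ in $\F_p[[U]]$ is nonzero. Let $g_1,\dots,g_d$ be topological generators of $U$. The graded ring of $\F_p[[U]]$ for its maximal ideal is a polynomial ring in the symbols $x_i$ of the $g_i-1$ \cite[Theorem 7.24]{DDMS99}. As $(g_i-1)^{p^n}=g_i^{p^n}-1$, we get
$$\rank_{\Z_p}M_{U_n}\le\dim_{\F_p}\F_p[x_1,\dots,x_d]/(\operatorname{gr}\bar f,x_1^{p^n},\dots,x_d^{p^n})=O(p^{(d-1)n}).$$
Every finitely generated torsion module is a quotient of a finite sum of such modules, which settles the case $r=0$. In general there are maps $R^r\to M$ and $M\to R^r$ with torsion cokernels. Since coinvariants are right exact, the first gives the upper bound and the second the lower bound.
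\end{proof}

A torsion-free compact $p$-adic Lie group is a pro-$p$ group, because its Sylow subgroups at the other primes are finite.

\begin{thm}\cite{Laz65}, \cite{Se65}, \cite{Br66}\label{regular}
Let $G$ be a torsion-free compact $p$-adic Lie group and let $\cO$ be the ring of integers of a finite extension of $\Q_p$. Then $\cO[[G]]$ is a Noetherian local ring of finite global dimension.
\end{thm}

\begin{cor}\label{integer}
In this setting, let $d=\dim G\ge1$ and let $U\subseteq G$ be an open normal uniform subgroup. For every finitely generated $\cO[[G]]$-module $M$ there is an integer $r(M)$ such that
$$\rank_{\cO}M_{U_n}=r(M)[G:U_n]+O(p^{(d-1)n}).$$
\end{cor}
\begin{proof}
By Theorem \ref{regular}, $M$ has a finite resolution by free $\cO[[G]]$-modules of finite rank. Let $r(M)$ be the alternating sum of their ranks. The ring $\cO[[G]]$ is free of rank $[\cO:\Z_p][G:U]$ over $\Z_p[[U]]$. So $M$ has rank $r(M)[\cO:\Z_p][G:U]$ over $\Z_p[[U]]$, and Theorem \ref{harris} applies.
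\end{proof}

We call $r(M)$ the rank of $M$ over $\cO[[G]]$. It is additive in exact sequences.

\subsection{Galois cohomology with restricted ramification}

\begin{thm}\cite[(8.3.18), (8.3.20), (8.6.10), (10.3.7)]{NSW08}\label{nsw}
Let $F$ be a number field and $S$ a finite set of places containing those above $p$ and $\infty$.
\begin{enumerate}[(i)]
\item The groups $H^i(\Gal_{F,S},A)$ are finite for every finite module $A$ of $p$-power order.
\item If $p$ is odd or $F$ is totally imaginary, then $\mathrm{cd}_p\Gal_{F,S}\le2$.
\item Restriction gives an isomorphism $H^3(\Gal_{F,S},\Z/p)\cong\bigoplus_{v\ \mathrm{real}}H^3(F_v,\Z/p)$.
\item The $\Z_p$-rank of $H_2(\Gal_{F,S},\Z_p)$ is $\delta(F)$.
\end{enumerate}
\end{thm}

\section{A reduction to finite layers}

The purpose of this section is the following statement.

\begin{prop}\label{reduction}
Let $L/K$ be a $p$-adic Lie extension of dimension $d$. Suppose that
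$$\delta_{K_n}(\psi)=O(p^{(d-1)n})$$
for every finite order character $\psi$ of $\Gal_K$. Then the conclusions of Theorem \ref{main} hold for $L/K$.
\end{prop}

We first pass from finite layers to the limit. The description of $H_2$ used here is standard, compare \cite{Ng84} and \cite{OV02}.

\begin{lem}\label{criterion}
Let $F_\infty/F_0$ be a $p$-adic Lie extension with uniform Galois group $U$ of dimension $d$, and let $F_n$ be the fixed field of $U_n$. If $p=2$, assume that $F_0$ is totally imaginary. If $\delta(F_n)=o(p^{dn})$, then the weak Leopoldt conjecture holds for $F_\infty$.
\end{lem}
\begin{proof}
Fix $S$, put $\Gamma=\Gal_{F_0,S}$, and let $N$ be the kernel of $\Gamma\to U$. By Theorem \ref{nsw}(ii), $\Z_p$ has a resolution of length two by projective compact $\Z_p[[\Gamma]]$-modules. Its $N$-coinvariants form a complex
$$P_\bullet:\quad P_2\xrightarrow{\ \partial\ }P_1\longrightarrow P_0$$
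of projective compact $\Z_p[[U]]$-modules. This complex computes $H_*(N,\Z_p)$, and its $U_n$-coinvariants compute $H_*(\Gal_{F_n,S},\Z_p)$. After removing a contractible direct summand, we may assume that the differentials vanish modulo the maximal ideal $\mathfrak{m}$ of $\Z_p[[U]]$. Then $P_i/\mathfrak{m}P_i=H_i(\Gamma,\F_p)$ is finite by Theorem \ref{nsw}(i), so $P_i$ is free of some finite rank $b_i$.

Let $C$ be the cokernel of $\partial$. The module $H_2(N,\Z_p)=\ker\partial$ has rank $w=b_2-b_1+\rank C$. On the other hand, Theorem \ref{nsw}(iv) and Theorem \ref{harris} give
$$\delta(F_n)=(b_2-b_1)p^{dn}+\rank_{\Z_p}C_{U_n}=wp^{dn}+O(p^{(d-1)n}).$$
The hypothesis forces $w=0$. A submodule of rank zero of a free module over a domain is zero, so $H_2(N,\Z_p)=0$. Its Pontryagin dual is $H^2(N,\Q_p/\Z_p)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
Put $K''=K'$ if $p$ is odd and $K''=K'(\sqrt{-1})$ if $p=2$. The extension $K_nK''/K_n$ is abelian, and each of its characters is the restriction of a character $\psi$ of $\Gal(K''/K)$. By (\ref{ind}),
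$$\delta(K_nK')\le\delta(K_nK'')\le\sum_\psi\delta_{K_n}(\psi)=O(p^{(d-1)n}).$$
This is the required estimate.

Choose $m$ with $L\cap K''\subseteq K_m$. Restriction identifies $\Gal(LK''/K_nK'')$ with $U_n$ for all $n\ge m$. Lemma \ref{criterion}, applied to the uniform group $U_m$, proves the weak Leopoldt conjecture for $LK''$. This finishes the proof for odd $p$.

Let $p=2$, and note that $\sqrt{-1}\in K_S$. By restriction and corestriction, the group
$$H=H^2(\Gal(K_S/LK'),\Q_2/\Z_2)$$
is killed by $2$. It is the direct limit of the groups $H_F=H^2(\Gal_{F,S},\Q_2/\Z_2)$ over number fields $F$ with $K\subseteq F\subseteq LK'$. By Theorem \ref{nsw}(iii), the connecting homomorphism for multiplication by $2$ gives an injection
$$H_F/2H_F\hookrightarrow H^3(\Gal_{F,S},\Z/2)\cong\bigoplus_{v\ \mathrm{real}}H^3(F_v,\Z/2).$$
This map factors through $\bigoplus_{v\ \mathrm{real}}H^2(F_v,\Q_2/\Z_2)$, which is zero because $\Q_2/\Z_2$ is divisible. Hence $H_F=2H_F$ for every $F$, and $H=2H=0$.
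\end{proof}

\section{Proofs}

Throughout this section $L/K$ is a $p$-adic Lie extension with torsion-free Galois group $G$, and $V\neq0$ is an Artin representation of $\Gal_K$. As $G$ has no element of order $2$, the archimedean places of $K$ split completely in $L$. Therefore
\begin{equation}\label{split}
d_{K_n}^+(V)=[K_n:K]\,d_K^+(V).
\end{equation}

\subsection{Integrality}\label{integrality}

We prove Theorem \ref{general}(i). Choose $S$ so that $L/K$ and $V$ are unramified outside $S$, and put $\Gamma=\Gal_{K,S}$. Let $E/\Q_p$ be a finite extension over which $V_p$ is defined, with ring of integers $\cO$ and uniformizer $\varpi$. Let $T$ be a $\Gamma$-stable $\cO$-lattice in a model of $V_p$ over $E$, and put $D=T\otimes_\cO E/\cO$.

Let $A$ be the module of locally constant functions $G\to D$. It has commuting actions of $\Gamma$ and $G$, given by
$$(\gamma f)(g)=\gamma\left(f(\bar\gamma^{-1}g)\right),\qquad (hf)(g)=f(gh),$$
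where $\bar\gamma$ is the image of $\gamma$ in $G$. A continuous cocycle $\Gamma\to A$ has finite image, so $Z^1(\Gamma,A)$ is a discrete $G$-module. Let $M$ be its Pontryagin dual, a compact $\cO[[G]]$-module.

Forming $Z^1(\Gamma,-)$ is left exact. So the quotient of $M$ by the maximal ideal of $\cO[[G]]$ is dual to
$$Z^1(\Gamma,A^G[\varpi])=Z^1(\Gamma,D[\varpi]),$$
which is finite by Theorem \ref{nsw}(i). By Nakayama's lemma for compact modules, $M$ is finitely generated.

In the same way $M_{U_n}$ is dual to $Z^1(\Gamma,A^{U_n})$, and $A^{U_n}\cong\Ind_{K_n}^KD$. The $\cO$-coranks of $H^1(\Gamma,A^{U_n})$ and of the module of coboundaries equal the dimensions of the corresponding spaces for $\Ind_{K_n}^KV_p$. By Lemma \ref{cocycles}, (\ref{ind}) and (\ref{split}),
\begin{align*}
\rank_\cO M_{U_n}&=\dim Z^1(\Gamma,\Ind_{K_n}^KV_p)\\
&=\delta_{K_n}(V)+[K_n:K]\left(([K:\Q]+1)\dim V-d_K^+(V)\right).
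\end{align*}
Corollary \ref{integer} now gives the asymptotic formula, with the integer
\begin{equation}\label{evalue}
e(V)=r(M)-([K:\Q]+1)\dim V+d_K^+(V).
\end{equation}
It is nonnegative because the defects are.

\subsection{The upper bound}

We prove Theorem \ref{general}(ii). The bound in Proposition \ref{artin} is at most $u/2$, with equality only when $c$ acts as a scalar. For the strict inequality we need a saving proportional to $[K_n:K]$, so we measure how far $c$ is from being central.

For $g\in\Gal_\Q$ put $\gamma_g=cgcg^{-1}$. For an Artin representation $W$ of $\Gal_\Q$ define
$$\beta(W)=\int_{\Gal_\Q}\left(\dim W-\operatorname{Re}\tr(\gamma_g\mid W)\right)dg,$$
where $dg$ is the Haar probability measure. This is additive in $W$. The integrand is locally constant and nonnegative, and it vanishes exactly when $\gamma_g$ acts trivially. Thus $\beta(W)\ge0$, with equality if and only if the field cut out by $W$ is CM.

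\begin{lem}\label{saving}
Every Artin representation $W$ of $\Gal_\Q$ satisfies
$$\delta_\Q(W)\le\frac{d_\Q^+(W)}{2}-\frac{\beta(W)}{16}.$$
\end{lem}
\begin{proof}
By additivity we may assume that $W$ is irreducible. Put $t=\dim W$ and $u=d_\Q^+(W)$, so that $0\le u\le t$ and $c$ has trace $2u-t$. By Schur's lemma, the average of $gcg^{-1}$ acts on $W$ as the scalar $(2u-t)/t$. Hence
$$\beta(W)=t-\frac{(2u-t)^2}{t}=\frac{4u(t-u)}{t}.$$
By Proposition \ref{artin},
\[
\frac u2-\delta_\Q(W)\ge\frac u2-\frac{u^2}{u+t}=\frac{u(t-u)}{2(u+t)}\ge\frac{u(t-u)}{4t}=\frac{\beta(W)}{16}.\qedhere
\]
\end{proof}

A saving at one layer persists, up to a factor of two, at all higher layers.

\begin{lem}\label{persist}
For number fields $K\subseteq F\subseteq F'$ one has
$$\frac{\beta(\Ind_{F'}^\Q V)}{[F':\Q]}\ge\frac12\cdot\frac{\beta(\Ind_F^\Q V)}{[F:\Q]}.$$
\end{lem}
\begin{proof}
Define a function on $\Gal_\Q$ by
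$$\varepsilon_F(h)=\begin{cases}\dim V-\operatorname{Re}\tr(h\mid V)&\text{if }h\in\Gal_F,\\ \dim V&\text{otherwise.}\end{cases}$$
The formula for an induced character gives
$$\frac{\beta(\Ind_F^\Q V)}{[F:\Q]}=\int_{\Gal_\Q}\int_{\Gal_\Q}\varepsilon_F(x^{-1}\gamma_gx)\,dx\,dg,$$
and likewise for $F'$. We have $0\le\varepsilon_F\le2\dim V$. On $\Gal_{F'}$ the functions $\varepsilon_{F'}$ and $\varepsilon_F$ agree, and elsewhere $\varepsilon_{F'}=\dim V$. So $\varepsilon_{F'}\ge\varepsilon_F/2$ everywhere.
\end{proof}

Fix $m\ge0$ and apply Lemma \ref{saving} to $W=\Ind_{K_n}^\Q V$ for $n\ge m$. Using (\ref{ind}), (\ref{split}) and Lemma \ref{persist}, we obtain
$$\frac{\delta_{K_n}(V)}{[K_n:K]}\le\frac{d_K^+(V)}{2}-\frac{\beta(\Ind_{K_m}^\Q V)}{32[K_m:K]}.$$
The left side tends to $e(V)$ as $n\to\infty$, so $e(V)\le d_K^+(V)/2$.

If equality holds, then $\beta(\Ind_{K_m}^\Q V)=0$ for every $m$, so the field cut out by $\Ind_{K_m}^\Q V$ is CM. An element acting trivially on this representation lies in $\Gal_{K_m}$ and acts trivially on $V$. Hence that field contains $K_m$ and the field cut out by $V$. As $m$ is arbitrary, $L$ and the field cut out by $V$ are both CM. This completes the proof of Theorem \ref{general}.

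\subsection{Case (i)}

We turn to Theorem \ref{main}. Let $\psi$ be a finite order character of $\Gal_K$. In case (i) the field $K$ has one archimedean place, so $d_K^+(\psi)\le1$. By Theorem \ref{general}, $e(\psi)$ is an integer with $0\le e(\psi)\le1/2$. Hence $e(\psi)=0$, that is, $\delta_{K_n}(\psi)=O(p^{(d-1)n})$. Proposition \ref{reduction} gives the theorem in this case.

\subsection{Cases (ii) and (iii)}

Here $K$ has two archimedean places, so $d_K^+(\psi)\le2$. The field $L$ is not CM. In case (iii) this is assumed, and in case (ii) it holds because $K$ has both a real and a complex place. The strict inequality in Theorem \ref{general}(ii) gives $e(\psi)<1$. Again $e(\psi)=0$, and Proposition \ref{reduction} completes the proof of Theorem \ref{main}.

\subsection{The rank of the Iwasawa module}

Let $X_S(L)$ be the maximal abelian pro-$p$ quotient of $\Gal(K_S/L)$, and let $(r_1,r_2)$ be the signature of $K$.

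\begin{cor}
Let $L/K$ be a $p$-adic Lie extension with torsion-free Galois group $G$. Then
$$r_2\le\rank_{\Z_p[[G]]}X_S(L)\le r_2+\frac{r_1+r_2}{2},$$
and the second inequality is strict if $L$ is not CM. In the cases of Theorem \ref{main} the rank equals $r_2$.
\end{cor}
\begin{proof}
Take $V=\mathbf{1}$ and $\cO=\Z_p$ in \S\ref{integrality}. Then $A^\Gamma=\Q_p/\Z_p$, and $H^1(\Gamma,A)$ is dual to $X_S(L)$ by Shapiro's lemma. Dualizing $0\to A^\Gamma\to A\to Z^1(\Gamma,A)\to H^1(\Gamma,A)\to0$ gives an exact sequence
$$0\to X_S(L)\to M\to\Z_p[[G]]\to\Z_p\to0.$$
The last term has rank zero since $d\ge1$. By (\ref{evalue}), $X_S(L)$ has rank $r(M)-1=r_2+e(\mathbf{1})$. Now apply Theorem \ref{general}, noting that $d_K^+(\mathbf{1})=r_1+r_2$.
\end{proof}

\begin{rem}\label{limit}
Among base fields of unit rank at most one, Theorem \ref{main} omits the real quadratic fields, and the quartic CM fields when $L$ is CM. There Theorem \ref{general} gives only $e(\psi)\le1$. The obstacle is the case $u=t$ of Theorem \ref{roy}, which allows a square matrix to have half the maximal rank. Excluding this even for $2\times2$ matrices would prove the $p$-adic four exponentials conjecture.
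\end{rem}

\end{document}
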